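\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}\newcommand{\F}{\mathbb F}
\newcommand{\mf}{\mathfrak}\newcommand{\bd}{\mathbf d}\newcommand{\bw}{\mathbf w}
\newcommand{\poly}{\mathrm{poly}}\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\ad}{\mathrm{ad}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title{Polynomial exponents in the equidistribution of nilsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the Green--Tao equidistribution theorem with an exponent that is polynomial in the dimension and the degree, whatever the step. This extends Vinogradov's polynomial saving for Weyl sums to all nilmanifolds. In place of Weyl differencing we use Karatsuba's mean value estimate and an induction on scales for entropy.
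\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation}
If a Weyl sum of degree $k$ and length $N$ has size at least $\delta N$, then its coefficients are very close to rationals with denominator $O(\delta^{-A})$. Weyl differencing gives an exponent $A$ that is exponential in $k$. Vinogradov's mean value method gives one that is polynomial in $k$, see \cite[Chapter 5]{V}.

Green and Tao \cite[Theorem 2.9]{GT}, quantifying a theorem of Leibman \cite{Lei}, extended this statement to polynomial sequences of degree $k$ on nilmanifolds of dimension $m$, with an unspecified exponent $A(m,k)$. Leng \cite{Leng} showed that $A$ is polynomial in $m$ when the step and the degree are fixed. Both proofs use repeated differencing, so their exponents grow at least exponentially with the step.

This leaves the problem of whether Vinogradov's polynomial dependence holds on every nilmanifold. Flaminio and Forni obtained savings that decay quadratically in the step for quasi-abelian nilflows and almost every starting point \cite{FF14}, and for a class of filiform nilflows \cite{FF23}. Kim \cite{Kim} extended the almost everywhere result under a transversality condition on the Lie algebra. We know of no earlier subexponential bound for general nilmanifolds. Here we prove a polynomial one.

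Cook, Hughes, Li, Mudgal, Robert and Yung \cite{CHLMRY} recast Karatsuba's proof \cite{Kar} of the mean value theorem as a decoupling argument. We use the classical estimate, which by orthogonality needs only a bound on the coefficients of the exponential sum. On a short progression, a nilsequence is a polynomial phase multiplied by coefficients that come from a nilmanifold of lower step. Karatsuba's estimate can therefore be applied with no information about that nilmanifold, and we never induct on the step.

\subsection*{Notation}
We write $\poly$ for a quantity between $1$ and $(mk)^C$, with $C$ absolute, which may change from line to line. Constants in $O(\cdot)$ and $\lesssim$ may depend on the nilmanifold, its filtration and its metric, but not on $g,F,N,\delta$. In proofs we take $\delta$ smaller than any such constant. We write $[N]=\{1,\dots,N\}$, $e(x)=e^{2\pi ix}$ and $\|x\|=\operatorname{dist}(x,\Z)$. Averages are denoted by $\E$ and Shannon entropy by $H$. Logarithms have base $2$.

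\subsection{Nilmanifolds and polynomial sequences}
We refer to \cite{GT} for background. Let $G$ be a connected, simply connected nilpotent Lie group of dimension $m\ge1$, with Lie algebra $\mf g$ and a lattice $\Gamma$. Fix $k\ge2$ and a filtration $G=G_0=G_1\supset\dots\supset G_{k+1}=\{1\}$ by connected rational subgroups with $[G_i,G_j]\subset G_{i+j}$. A right-invariant Riemannian metric on $G$ induces a metric on $G/\Gamma$. The norm $\|F\|_{\rm Lip}$ is the sum of the supremum norm and the Lipschitz constant.

Let $\mf p_r$ be the Lie algebra of polynomials $\sum_\beta X_\beta t^\beta$ in $r$ variables with $X_\beta\in\mf g_{|\beta|}$, and let $\Pi_r=\exp\mf p_r$. The maps in $\Pi_r$ sending $\Z^r$ into $\Gamma$ form a lattice $\Pi_r^\Gamma$. Elements of $\Pi_1$ are the \emph{polynomial sequences} of degree at most $k$. We fix rational bases of these Lie algebras, and \emph{integral} refers to those bases.

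A \emph{horizontal character} is a continuous homomorphism $\eta:G\to\R$ with $\eta(\Gamma)\subset\Z$. We identify it with its differential, whose norm is $|\eta|$.

\subsection{The main result}
\begin{thm}\label{thm:main}
There is an absolute constant $C_0$ such that the following holds with $A=(mk)^{C_0}$. Let $g\in\Pi_1$, $N\ge1$, $0<\delta<1$ and $\|F\|_{\rm Lip}\le1$. Suppose that
\[
\Big|\E_{n\in[N]}F(g(n)\Gamma)-\int_{G/\Gamma}F\Big|\ge\delta .
\]
Then there is a horizontal character $\eta$ with $0<|\eta|\lesssim\delta^{-A}$ such that the coefficients of $\eta(g(n))=\sum_j\alpha_jn^j$ satisfy $\|\alpha_j\|\lesssim\delta^{-A}N^{-j}$ for $1\le j\le k$.
\end{thm}

Linear orbits are polynomial for the lower central series, so for them $A=(2m)^{O(1)}$, with an absolute constant in the exponent.

\begin{cor}\label{cor:flow}
Let $X\in\mf g$ and $c,\nu>0$. Suppose that $|\eta(X)|\ge c|\eta|^{-\nu}$ for every horizontal character $\eta\ne0$. Then for $T\ge1$,
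\[
\sup_{y\in G/\Gamma}\Big|\frac1T\int_0^TF(\exp(tX)y)\,dt-\int_{G/\Gamma}F\Big|\lesssim_{X,c,\nu}T^{-\frac1{(1+\nu)A}}\|F\|_{\rm Lip}.
\]
The same bound holds for the averages of $F(a^ny)$ over $n\le T$ if $\|\eta(a)\|\ge c|\eta|^{-\nu}$ for all $\eta\ne0$.
\end{cor}

Some power of $m$ is necessary. The distance to a set of $N$ points has mean $\gtrsim N^{-1/m}$, while a two-dimensional horizontal torus allows $\nu=2$. On such nilmanifolds $A\ge m/3$.

We do not optimize $C_0$, and in the special cases above the known exponents are better. Also, \cite{GT,Leng} track how the multiplicative constant depends on the structure constants of $G/\Gamma$, and we do not. Our result concerns the exponent.

Section \ref{sec:facts} contains two general lemmas. Section \ref{sec:sketch} presents the argument for Weyl sums in the form we need and explains the new difficulty. Section \ref{sec:main} overcomes that difficulty, and Section \ref{sec:proof} completes the proofs. The appendix treats polynomials that are often close to integers.

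\section{Boxes and some basic facts about entropy}\label{sec:facts}
Let a simply connected nilpotent Lie group act on a set, with all orbit maps injective on one fixed neighborhood of the identity. A \emph{box} is a symmetric convex body $B$ in the Lie algebra with $[B,B]\subset B$. A set is \emph{$B$-bounded} if any two of its points differ by an element of $\exp(CB)$, where $C=O(1)$.

Let $Y$ be a random point with finitely many values. Choose a maximal set of values, called centers, no two of which differ by an element of $\exp B$. Let $Y_B$ be a function of $Y$ that selects a center in $(\exp B)Y$. Its level sets, the \emph{cells}, are $B$-bounded by the Baker--Campbell--Hausdorff formula.

\begin{lemma}\label{lem:box}
(i) If $B'\subset CB$ are boxes, a $B$-bounded set meets $O(|B|/|B'|)$ cells of $Y_{B'}$.

(ii) If $B$, $B'$ and $B+B'$ are boxes of sufficiently small diameter, then
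\[
H(Y_{B\cap B'})+H(Y_{B+B'})\le H(Y_B)+H(Y_{B'})+O(1).
\]
\end{lemma}
\begin{proof}
In (i), write the relevant centers as $\varepsilon_iy$ with $\varepsilon_i\in\exp(O(1)B)$. For a small constant $c$, the sets $\exp(cB')\varepsilon_i$ are disjoint and lie in $\exp(O(1)B)$. Now compare volumes.

In (ii), injectivity shows that the intersection of a cell of $Y_B$ with a cell of $Y_{B'}$ is $(B\cap B')$-bounded. So the pair $(Y_B,Y_{B'})$ determines $Y_{B\cap B'}$, and each of its members determines $Y_{B+B'}$, up to $O(1)$ choices. Apply submodularity of entropy.
\end{proof}

\begin{lemma}\label{lem:fourier}
Let $x$ be a random point of $\T^r$, $r\le2$, and let $M\ge1$ be an integer. For $i$ in a finite set $I$, let $\psi_i\ge0$ be a random variable and let $E_i$ be a union of at most $J$ cubes of side $1/M$. Suppose that
\[
\sum_i\E\psi_i\le\Sigma,\qquad\sum_i\E\psi_i1_{E_i}(x)\ge\beta\Sigma>0,\qquad J\le c\beta^2M^r,
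\]
where $c$ is a small absolute constant. Then $|\E\psi_ie(q\cdot x)|\gtrsim\beta\Sigma M^{-r/2}/|I|$ for some $i$ and some $q\in\Z^r$ with $0<|q|_\infty\le M$.
\end{lemma}
\begin{proof}
Choose $i$ with $\E\psi_i1_{E_i}(x)\ge\frac\beta2(\E\psi_i+\Sigma/|I|)$. Let $\mu$ be the law of $x$ under the normalized weight $\psi_i$. Positivity of the Fej\'er kernel and Cauchy--Schwarz give $\sum_{|q|_\infty\le M}|\widehat\mu(q)|^2\gtrsim\beta^2M^r/J$. This sum is therefore at least $2$, and $q=0$ contributes only $1$.
\end{proof}

\section{Sketch of the argument for Weyl sums}\label{sec:sketch}
Steps 1 and 2 are proved in full, because we use them later.

\subsection{Step 1: Passing to short progressions}
Suppose that $|f|\le1$ on $\Z$ and $|\E_{n\in[N]}f(n)|\ge\delta$. Let $N_1=\lfloor\delta N/(10M)\rfloor\ge1$. A shift by $bt$ with $b\in[N_1]$ and $t\in[M]$ changes the average by at most $\delta/5$. Hence at least $\delta N/4$ integers $n\in[N]$ satisfy
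\begin{equation}\label{eq:good}
|\E_{t\in[M]}f(n+bt)|\ge\delta/4\quad\text{for at least $\delta N_1/4$ values of }b\in[N_1].
\end{equation}

\subsection{Step 2: Applying Karatsuba's estimate}
\begin{lemma}\label{lem:kar}
There is an integer $M$ with $\delta^{-5}\le M\le\delta^{-\poly}$ and the following property. Let $|c_t|\le1$ and $S(\alpha)=\E_{t\in[M]}c_te(\alpha_1t+\dots+\alpha_kt^k)$. Then the first coordinates of the points $\alpha\in\T^k$ with $|S(\alpha)|\ge\delta/8$ lie in $O(M^{1/2})$ arcs of length $1/M$.
\end{lemma}
\begin{proof}
For $r=kl$, Karatsuba's iteration gives
\[
\int_{\T^k}|S|^{2r}\lesssim_{r} M^{-\frac{k(k+1)}2+\frac{k^2}2(1-\frac1k)^l}.
\]
For bounded coefficients this follows by orthogonality from \cite[Theorem 5.1]{V}; its decoupling form is \cite[Corollary 1.2]{CHLMRY}. Take $l=\lceil k\log(2k^2)\rceil$, so that the last term of the exponent is at most $1/4$. If $|S(\alpha)|\ge\delta/8$, then $|S|\ge\delta/16$ on a box around $\alpha$ with sides comparable to $\delta M^{-j}$. A $1/M$-separated set of first coordinates therefore has $O(\delta^{-2r-k}M^{1/4})$ elements. Take $M=\lceil\delta^{-8r-4k}\rceil$.
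\end{proof}

\subsection{Step 3: Finding a linear relation}
Let $f=e(\varphi)$ with $\varphi$ a polynomial. The linear coefficient of $\varphi(n+bt)$ is $b\varphi'(n)$. By Steps 1 and 2, many multiples of $\varphi'(n)$ lie in a set of small measure. So $\|q\varphi'(n)\|\le\delta^{-\poly}/N$ for some $0<q\le\delta^{-\poly}$.

\subsection{Step 4: Varying the base point}
One value of $q$ serves for many $n$. Interpolation, as in the appendix, then gives rational approximations to all the nonconstant coefficients of $\varphi$.

\subsection{Adapting Steps 1--4 to nilmanifolds}
For a nilsequence, the $c_t$ depend on the position of the progression in a quotient nilmanifold. Step 2 now says only that a linear phase in $b$ can be predicted from this position. The position has coordinates of degrees $1,\dots,k$ in $b$. To carry out Step 3 we must show that the coordinates of degree one already predict the phase.

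We do this with two-dimensional progressions. Their coordinates of degree $j$ transform under $SL_2(\Z)$ like binary forms of degree $j$. These representations have different weights, and an entropy inequality uses this to improve the prediction without refining the coordinates of higher degree. Eventually those coordinates carry too little information to matter.

In Step 4 the relation at $n$ is expressed in a frame that moves with $n$. We deal with this by quantitative nondivergence.

\section{The main lemma}\label{sec:main}
Let $Z$ be the last nontrivial term of the lower central series of $G$, and let $\mf z$ be its Lie algebra. We take our basis of $\mf g$ to contain a basis of $\log(Z\cap\Gamma)$. Fix a prime $P\in[N,2N]$. For $n\in\Z$, factor
\begin{equation}\label{eq:factor}
g(n+t+Pu)=a_n(t,u)\gamma_n(t,u),
\end{equation}
where $\gamma_n\in\Pi_2^\Gamma$ and $a_n$ lies in a fixed compact subset of $\Pi_2$. Put $\omega_n=a_n^{-1}\partial_ta_n\in\mf p_2$. The variable $u$ will let us work modulo $P$; compare \cite{Man}.

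\begin{lemma}\label{lem:main}
There is $Q=\delta^{-\poly}$ such that the following holds for $N\ge Q$. Let $\xi\in\mf g^*$ be integral and nonzero on $\mf z$, with $|\xi|\le\delta^{-1}$. Suppose that $\|F\|_{\rm Lip}\le1$, that $F(\exp(z)y)=e(\xi(z))F(y)$ for $z\in\mf z$, and that $|\E_{n\in[N]}F(g(n)\Gamma)|\ge\delta$.

Then for at least $\delta N/4$ integers $n\in[N]$ there is an integral $\lambda_n\in\mf p_2^*$ with
\[
|\lambda_n|\le Q,\qquad\|\lambda_n(\omega_n)\|\le Q/N,
\]
whose restriction to the $\mf z$-valued polynomials is a nonzero multiple of $z\mapsto\xi(z(0,0))$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:main}}
Take $M$ from Lemma \ref{lem:kar}, put $f(n)=F(g(n)\Gamma)$, and fix $n$ satisfying \eqref{eq:good}. Write $a=a_n$ and $\theta=\xi(\omega_n(0,0))$. Let $\Pi_r^Z$ be the group of $Z$-valued elements of $\Pi_r$, and let $\mathcal N_r=\Pi_r/\Pi_r^Z\Pi_r^\Gamma$, a compact nilmanifold. We identify $\F_P$ with the integers in $(-P/2,P/2)$.

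\subsubsection{Correlation with a linear phase}
Let $y(b)\in\mathcal N_1$ be the class of $t\mapsto g(n+bt)$, or equivalently of $t\mapsto a(bt,0)$. These points lie in one compact orbit of the group of maps that are trivial at $t=0$. We measure distances within that orbit.

Put $\rho=M^{-k-1}$. If $y(b')$ is within $2\rho$ of $y(b)$, then
\[
a(b't,0)=\varepsilon(t)\,a(bt,0)\exp(z(t))\,\gamma(t).
\]
Here $\log\varepsilon=O(\rho)$ in $\mf p_1$, the polynomial $z$ is $\mf z$-valued, $\gamma\in\Pi_1^\Gamma$, and all three are trivial at $0$. Consequently
\[
f(n+b't)=f(n+bt)e(\xi(z(t)))+O(1/M)\qquad(t\in[M]).
\]
The vectors $\gamma'(0)$ have a common denominator $q_0=O(1)$. Differentiating at $0$ therefore gives
\[
(b'-b)q_0\theta\equiv q_0\xi(z'(0))+O(1/M)\pmod1.
\]
Let $\theta_0\in P^{-1}\Z$ be nearest to $q_0\theta$. Fix $b$, and consider the $b'\in[N_1]$ as above that satisfy the inequality in \eqref{eq:good}. By Lemma \ref{lem:kar} with $c_t=f(n+bt)$, the points $b'\theta_0$ lie in $O(M^{1/2})$ arcs of length $1/M$.

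Take a maximal $\rho$-separated subset $\{y_i\}$ of $\{(y(b),b/P):b\in[N_1]\}$. For $b\in\F_P$ put
\[
\psi_i(b)=\max\big(0,\,2-\rho^{-1}\operatorname{dist}((y(b),b/P),y_i)\big).
\]
There are at most $\delta^{-\poly}$ of these functions. They have bounded overlap and vanish for $|b|>2N_1$. Apply Lemma \ref{lem:fourier} with $x=b\theta_0$, with $\Sigma$ comparable to $N_1/P$, and with $\beta\gtrsim\delta$. We obtain $\psi=\psi_i$ and $\vartheta\in P^{-1}\Z$ such that
\begin{equation}\label{eq:corr}
|\E_{b\in\F_P}\psi(b)e(-b\vartheta)|\ge\delta_1,\qquad\vartheta=q\theta+O(M/P),\qquad0<|q|\lesssim M,
\end{equation}
where $q\in\Z$ and $\delta_1=\delta^{\poly}\le\rho$.

\subsubsection{Entropy of two-dimensional progressions}
From now on $b=(b_1,b_2)$ is uniform in $\F_P^2\setminus\{0\}$ and $t=(t_1,t_2)$. Define
\[
x=\vartheta b\in\T^2,\qquad Y(b)=\big([g(n+b\cdot t+Pu)],\,b/P\big)\in\mathcal N_3\times\R^2.
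\]
The acting group is the product of $\R^2$ with the subgroup of $\Pi_3/\Pi_3^Z$ of maps that are trivial at $t=0$. Its Lie algebra is $V_1\oplus\dots\oplus V_k$, graded by degree in $t$, and has dimension $D\le\poly$. We regard $\R^2$ as the linear forms in $t$ and include it in $V_1$. Each $V_j$ is then a sum of copies of the space $S_j$ of binary forms of degree $j$.

With $C_1$ a large absolute integer, set
\[
K=C_1Dk^5,\qquad\kappa=\lceil500\log(1/\delta_1)\rceil,\qquad\tau=K\kappa,\qquad L=K^3\kappa.
\]
These will be the size of the errors ($\kappa$), of one step ($\tau$) and of the depths ($L$). Since $2^L=\delta^{-\poly}$, we may assume $P>2^L$. Call $\bd\in\Z^k$ \emph{admissible} if
\[
d_k\ge10kL,\qquad d_j\ge d_{j+1}+L\quad(j<k),\qquad d_2\le19kL.
\]
Let $B_\bd$ be the product of the balls of radii $2^{-d_j}$ in $V_j$. This is a box, because brackets lie in $V_2\oplus\dots\oplus V_k$ and have size $O(2^{-20kL})$. The same is true of every symmetric convex body within a factor $O(2^{k\tau})$ of $B_\bd$.

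Write $Y_\bd=Y_{B_\bd}$, and let $x^\ell$ be the dyadic square of side $2^{-\ell}$ containing $x$. We study
\[
U(\bd,\ell)=H(x^\ell\mid Y_\bd).
\]
It is increasing in $\ell$ and, up to $O(1)$, decreasing in $\bd$.

An integer matrix $R$ that is invertible modulo $P$ preserves the law of $b$. It acts on $S_j$ and $V_j$ by the substitution $t\mapsto R^Tt$.

\begin{lemma}[Rescaling]\label{lem:rescale}
Let $R$ have entries $O(2^r)$, where $0\le r\le L$. A set on which $b/P$ varies by $O(2^{-L})$ splits into $O(1)$ parts, on each of which
\[
Y(b')=\exp(v)Y(b)\quad\Longrightarrow\quad Y(Rb')=\exp(Rv+R'v)Y(Rb).
\]
Here $R'$ is a linear map sending $V_j$ into $\bigoplus_{i>j}V_i$, and $R,R'$ act with norm $O(2^{kr})$. In particular, for admissible $\bd$ and $\bd+kr\mathbf1$, the variable $Y_{\bd+kr\mathbf 1}(b)$ determines $Y_\bd(Rb)$ up to $O(1)$ choices.
\end{lemma}
\begin{proof}
The reduction of $Rb$ is $Rb-Pc$, where $c\in\Z^2$ has size $O(2^r)$ and takes $O(1)$ values on the set. For fixed $c$, the first component of $Y(Rb)$ comes from that of $Y(b)$ by the substitution $(t,u)\mapsto(R^Tt,u-c\cdot t)$. This is an endomorphism of $\Pi_3$ that preserves $\Pi_3^Z$ and $\Pi_3^\Gamma$.
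\end{proof}

The induction starts from the following bound. Its proof uses pairwise independence in the manner of Goldreich and Levin \cite{GL}.

\begin{lemma}\label{lem:start}
If $\bd$ is admissible, then $U(\bd,L)\le\kappa/100$.
\end{lemma}
\begin{proof}
For $b$ uniform in $\F_P^2$, the points $b_1+ib_2$ with $i\in[2^L]$ are pairwise independent. By \eqref{eq:corr} and Chebyshev's inequality,
\[
|\E_{i\in[2^L]}\psi(b_1+ib_2)e(-ix_2)|\ge\delta_1/2
\]
outside an event of probability $O(\delta_1^{-2}2^{-L})$.

Fix $i$ and a cell of $Y_\bd$ on which $\psi(b_1+ib_2)$ is not identically zero. By the support of $\psi$, the integer $c$ nearest to $(b_1+ib_2)/P$ is constant on the cell. The point $y(b_1+ib_2-Pc)$ is obtained from $Y(b)$ by restriction to the line spanned by $(1,i,-c)$, so it varies by $O(2^{-9kL})$. Thus $\psi(b_1+ib_2)$ varies by at most $\delta_1/4$ on every cell.

By the large sieve, on each cell and outside the exceptional event, $x_2$ lies in $O(\delta_1^{-2})$ arcs of length $2^{-L}$. The same holds for $x_1$. Hence $U(\bd,L)\le4\log(1/\delta_1)+O(1)$.
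\end{proof}

\subsubsection{An averaging inequality}
For $0\le v<1$ define $\bw(v)\in\Z^k$ by
\[
w_j(v)=2\lfloor(j+1)v\rfloor-j.
\]
Thus $w_j$ runs through the weights of $S_j$ in increasing order. The next proof is a Harder--Narasimhan argument. Submodularity for boxes moved by a group is also used by B\'enard and He \cite{BH}, and entropy separates different weights in the joining theorems of \cite{EL}.

\begin{lemma}\label{lem:average}
Put $h(\bd,\ell)=H(Y_\bd,x^\ell)$. Given $\epsilon>0$, the following holds once $\tau$ is large in terms of $\epsilon$ and the filtered nilmanifold. For admissible $\bd$, for $\ell\ge L/2$, and for any $\vartheta\in P^{-1}\Z$,
\[
\int_0^1h\big(\bd+\tau\bw(v),\ell+\tau w_1(v)\big)\,dv\le h(\bd,\ell)+\epsilon\tau.
\]
\end{lemma}
\begin{proof}
A \emph{flag} $\phi$ is a choice of real subspaces $S_j^{-k}\subset\dots\subset S_j^k=S_j$ for every $j\in[k]$. Put $S_j^{-k-1}=0$ and
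\[
E_j=\sum_{|i|\le k}2^{-i\tau}\,(\text{unit ball of }S_j^i).
\]
Let $B_\phi$ be the box for $(Y,x)$ that has a factor $2^{-d_j}E_j$ in each copy of $S_j$ in $V_j$, and the factor $2^{-\ell}E_1$ for $x$.

Suppose the lemma fails along a sequence of instances with $\tau\to\infty$. Along an ultrafilter define
\[
\mathcal H(\phi)=\lim\tau^{-1}\big(H((Y,x)_{B_\phi})-h(\bd,\ell)\big).
\]
This function is bounded by Lemma \ref{lem:box}(i). Two flags have a common adapted basis. Their termwise sum and intersection therefore correspond to the sum and intersection of the boxes, up to factors depending only on the flags. So Lemma \ref{lem:box}(ii) gives
\[
\mathcal H(\phi+\phi')+\mathcal H(\phi\cap\phi')\le\mathcal H(\phi)+\mathcal H(\phi').
\]
Lemma \ref{lem:rescale} shows that $\mathcal H$ is $SL_2(\Z)$-invariant. The term $R'v$ is absorbed by the gaps $d_j-d_{j+1}\ge L$.

Fix a hyperbolic matrix in $SL_2(\Z)$, and apply Lemma \ref{lem:rescale} to a power of it whose norm is comparable to $2^\tau$. This gives $\mathcal H(\phi_0)\le0$, where $\phi_0$ is a fixed flag built from its eigenvectors. In $\phi_0$, the dimension of $S_j^i$ increases by one at $i=-j,-j+2,\dots,j$.

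Identify $\bw\in\{-k,\dots,k\}^k$ with the flag in which $S_j^i$ jumps from $0$ to $S_j$ at $i=w_j$. These are the only invariant flags, since each $S_j$ is irreducible. To reach a contradiction it suffices to prove
\begin{equation}\label{eq:flag}
\int_0^1\mathcal H(\bw(v))\,dv\le\mathcal H(\phi_0).
\end{equation}

Extend the chain $\{\bw(v)\}$ to a maximal chain $\bw^0<\bw^1<\cdots$ in $\{-k,\dots,k\}^k$. There is a function $\mathcal L(\bw)=\sum_jl_j(w_j)$ that equals $\mathcal H$ on this chain. As in Edmonds' greedy algorithm, $\mathcal L(\bw)\le\mathcal H(\bw)$ for all $\bw$. Indeed, telescope $\mathcal H$ along the points $\min(\bw,\bw^i)$. By submodularity, each nontrivial step contributes at least as much as the corresponding step of the chain.

Extend $\mathcal L$ to all flags by
\[
\mathcal L(\phi)=\sum_{j}\frac1{j+1}\sum_il_j(i)\dim(S_j^i/S_j^{i-1}).
\]
This extension is invariant and modular, and $\mathcal L(\phi_0)$ is the left side of \eqref{eq:flag}. So $\mathcal E=\mathcal H-\mathcal L$ is bounded, invariant, submodular, and nonnegative on invariant flags. We claim that $e_*=\inf\mathcal E$ is nonnegative.

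Suppose not, and call $\sum_{i,j}\dim S_j^i$ the rank of a flag. Take the largest rank on which the infimum of $\mathcal E$ is $e_*$. On larger ranks, $\mathcal E\ge e_*+2c$ for some $0<c<|e_*|$. Pick $\phi$ of the chosen rank with $\mathcal E(\phi)<e_*+c$. For every $R\in SL_2(\Z)$,
\[
\mathcal E(\phi+R\phi)\le2\mathcal E(\phi)-e_*<e_*+2c.
\]
Hence $\phi+R\phi$ has the same rank as $\phi$, so $\phi$ is invariant. This contradicts $\mathcal E(\phi)<0$ and proves \eqref{eq:flag}.
\end{proof}

\subsubsection{Reducing the error}
Each use of Lemma \ref{lem:average} will multiply our bound for $U$ by about $k^2$. The next lemma undoes this at a small additive cost in depth. It rests on a random projection, as in \cite{Kau}.

\begin{lemma}\label{lem:clean}
Let $\kappa'\in[\kappa,L/100]$ be an integer and let $L/2\le\ell\le KL$. Put $r=12\kappa'$, and suppose that $\bd$ and $\bd'=\bd+kr\mathbf1$ are admissible. If $U(\bd,\ell)\le\kappa'$, then $U(\bd',\ell-r)\le0.7\kappa'$.
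\end{lemma}
\begin{proof}
Let $I(b)$ be minus the logarithm of the probability of the cell containing $b$, either for $Y_{\bd'}$ or for $(Y_{\bd'},x^\ell)$. Let $R$ be a standard elementary generator of $SL_2(\Z)$. By Lemma \ref{lem:rescale}, the cells of $b$ and $Rb$ determine each other up to $O(1)$ choices. Comparison with the joint partition gives $\E|I(Rb)-I(b)|=O(1)$.

By Selberg's theorem the corresponding Schreier graphs on $\F_P^2\setminus\{0\}$ are expanders \cite[Section 4.4]{Lub}. The $L^1$ Poincar\'e inequality thus gives $\E|I-\E I|=O(1)$. Since $U(\bd',\ell)\le\kappa'+O(1)$, it follows that with probability $1-O(1/\kappa')$ the square $x^\ell$ lies in a list of at most $2^{2\kappa'}$ squares determined by $Y_{\bd'}$.

Fix an integer $i$ with $2r\le i\le\ell-r$. For $p\in[2^r]$ let $\pi(x)=px_1+2^rx_2$, and write $\pi(x)^i$ for its dyadic arc of length $2^{-i}$. If $2^{-i-9\kappa'}\le|\Delta|\lesssim2^{-i}$, the proportion of $p$ with $\|\pi(\Delta)\|\lesssim2^{-i}$ is $O(2^{-3\kappa'})$. Take a union bound over the centers of the listed squares. For some $p$, the data $(\pi(x)^i,x^i,Y_{\bd'})$ then determine $x^{i+9\kappa'}$ up to $O(1)$ choices, outside an event of probability $O(1/\kappa')$. That event contributes $O(1)$ to the entropy, so
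\[
U(\bd',i+9\kappa')-U(\bd',i)\le H(\pi(x)^i\mid x^i,Y_{\bd'})+O(1).
\]

Now change variables to $Rb=(pb_1+2^rb_2,b_1)$. The data $(x^i,Y_{\bd'})$ determine $\pi(x)^{i-r}$, $x_1^i$ and $Y_\bd(Rb)$ up to $O(1)$ choices. Hence the entropy on the right is at most
\[
H(x_1^i\mid x_1^{i-r},x_2^i,Y_\bd)+O(1).
\]
Interchanging $b_1$ and $b_2$ gives the same bound with the subscripts reversed. By the chain rule, these two conditional entropies add up to at most $H(x^i\mid x^{i-r},Y_\bd)$. Therefore
\[
U(\bd',i+9\kappa')-U(\bd',i)\le\tfrac12\big(U(\bd,i)-U(\bd,i-r)\big)+O(1).
\]

Sum over $i=i_0,i_0+9\kappa',\dots$ up to $\ell-r$, and average over $i_0\in[2r,2r+9\kappa')$. There are at most $K^4=O(1)$ terms. On average the intervals $(i-r,i]$ cover each integer at most $4/3$ times. Finally $U(\bd',i_0)\le\kappa/100$ by Lemma \ref{lem:start}. We conclude that $U(\bd',\ell-r)\le\kappa/100+\frac23\kappa'+O(1)$.
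\end{proof}

\subsubsection{The iteration}
Let $\mathcal W$ be the set of values of $\bw(v)$. Each is taken with probability at least $(k+1)^{-2}$, and the law of $\bw(v)$ is symmetric. The jump of $w_j$ at $v=1/(2r)$ is $2$ if $2r\mid j+1$ and $0$ otherwise. Summing these jumps over $r\le(k+1)/2$ with M\"obius weights shows that
\begin{equation}\label{eq:cycle}
(2,0,\dots,0)\text{ is a sum of at most $k+1$ elements of }\mathcal W.
\end{equation}

Define
\[
\mathcal D(\bd)=H(Y_\bd)-\int_0^1H(Y_{\bd+\tau\bw(v)})\,dv.
\]
We use Lemma \ref{lem:average} with $\epsilon=1/(10(k+1)K)$, which is allowed because $\delta$ is small. Its case $\vartheta=0$ gives $\mathcal D(\bd)\ge-\kappa/(10(k+1))$.

Say that $(\bd,\ell)$ is \emph{reached} if $U(\bd',\ell)\le\kappa$ for some admissible $\bd'\le\bd$. Then $U(\bd,\ell)\le2\kappa$. If also $\mathcal D(\bd)\le\kappa$, Lemma \ref{lem:average} and $U\ge0$ give
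\[
U(\bd+\tau\bw,\ell+\tau w_1)\le4(k+1)^2\kappa\qquad(\bw\in\mathcal W).
\]
Apply Lemma \ref{lem:clean} until the bound falls below $\kappa$. The costs form a geometric series with sum at most $\sigma=200k(k+1)^2\kappa$. So, as long as the parameters stay in the permitted ranges,
\begin{equation}\label{eq:step}
(\bd,\ell)\text{ reached},\ \mathcal D(\bd)\le\kappa\quad\Longrightarrow\quad(\bd+\tau\bw+\sigma\mathbf1,\ \ell+\tau w_1-\sigma)\text{ reached}.
\end{equation}

Choose the initial $d_j$ independently and uniformly among the integers in $(13k-3j+1)L+[0,L)$. A \emph{cycle} consists of the moves $\bd\mapsto\bd+\tau\bw+\sigma\mathbf1$, with $\bw$ running through the terms in \eqref{eq:cycle}. Perform $100kDK^2$ cycles. The terms $\sigma$ add up to at most $L$, and $k(k+1)\tau\le L/2$. Hence every depth vector that occurs is admissible and has $d_1\le KL$.

Each point of this path is uniform in a cube of side $L$. By Lemma \ref{lem:box}(i),
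\[
|H(Y_\bd)-H(Y_{\bd-\tau\bw})|\le2Dk\tau.
\]
By symmetry, $\mathcal D$ is an average of second differences. Translating the cube by $\tau\bw$ moves a proportion at most $k^2\tau/L$ of its points outside it. Thus at each point of the path
\[
\E\mathcal D\le2Dk^3\tau^2/L\le\kappa/(10(k+1)).
\]
Call a cycle \emph{good} if $\mathcal D\le\kappa$ before each of its moves. By the lower bound for $\mathcal D$ and Markov's inequality, each cycle is good with probability at least $4/5$. Fix an initial point for which at least half the cycles are good.

Start with $\ell=L$, which is reached by Lemma \ref{lem:start}. In a good cycle use \eqref{eq:step}, which increases $\ell$ by an amount between $\tau$ and $2\tau$. In any other cycle leave $\ell$ unchanged. The pair is still reached, since a full cycle increases every $d_j$. Throughout, $L/2\le\ell\le KL$. At the end,
\begin{equation}\label{eq:end}
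U(\bd,\ell)\le2\kappa,\qquad\ell\ge50kDL.
\end{equation}

It remains to discard the coordinates of higher degree. Let $\zeta$ consist of $1/P$ and the coordinates of $\omega_n(0,\cdot)$ modulo $\mf z$, in a fixed rational basis. Let $y^*$ be the dyadic cube of side $2^{-d_1}$ containing $(b_1\zeta,b_2\zeta)$ modulo $1$.

The part of $a(0,u)^{-1}a(b\cdot t,u)$ that is linear in $t$ is $(b\cdot t)\omega_n(0,u)$. On maps trivial at $t=0$, taking this part is a rational homomorphism. As $a$ is bounded, a level set of $y^*$ splits into $O(1)$ parts on which $Y$ varies by $O(2^{-d_1})$ in $V_1$ and by $O(1)$ in the other $V_j$. So it meets $O(2^{19kDL})$ cells of $Y_\bd$, and \eqref{eq:end} gives $H(x^\ell\mid y^*)\le\ell$.

With probability at least $1/3$, then, $x^\ell$ lies in a list of at most $2^{3\ell/2}$ squares determined by $y^*$. Majorize the cubes $y^*$ by multiples of products of Fej\'er kernels of degree less than $2^{d_1}$, with sum $O(1)$. Apply Lemma \ref{lem:fourier} with $r=2$ and side $2^{-\ell}$, expand the kernel, and sum the geometric series in $b_1$ and $b_2$. This gives
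\[
\|q_1\vartheta+\lambda'\cdot\zeta\|\le\delta^{-\poly}/P
\]
with $q_1\ne0$ and $\lambda'$ integral, both of size at most $\delta^{-\poly}$. Substitute $\vartheta=q\theta+O(M/P)$, absorb the coordinate $1/P$ into the error, and clear bounded denominators. This proves Lemma \ref{lem:main}.\qed

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:flow}}\label{sec:proof}
\subsection{Nondivergence}
We use the following case of Kleinbock and Margulis \cite[Theorem 4.1 and Proposition 3.2]{KM}.

Let $I$ be an interval and let $\mathcal S$ be a poset whose chains have at most $d$ elements. For $\Delta\in\mathcal S$, let $\psi_\Delta\ge0$ be a function on $\R$ whose square is a polynomial of degree at most $2d^2$. Assume that $\sup_I\psi_\Delta\ge1$, and that only finitely many $\psi_\Delta$ are below $1$ at any point. Let $0<\epsilon<1$. Then every $v\in I$ outside a set of measure $O_d(\epsilon^{1/d^2}|I|)$ has a possibly empty chain $\mathcal C$ with two properties: $\epsilon\le\psi_\Delta(v)\le1$ for $\Delta\in\mathcal C$, and $\psi_\Delta(v)\ge1$ for every other $\Delta$ comparable with all members of $\mathcal C$.

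\begin{lemma}\label{lem:km}
Let $h(v)$, $v\in\R$, be injective linear maps from $\R^d$ to a Euclidean space, polynomial in $v$ of degree at most $d$. Let $R\ge1$. There is a primitive sublattice $\Delta_0\subset\Z^d$ with $\sup_I\operatorname{covol}h(v)\Delta_0\le R^d$ such that, outside a subset of $I$ of measure $O_d(\epsilon^{1/d^2}|I|)$, every $\mu\in\Z^d$ with $|h(v)\mu|<\epsilon R$ lies in $\Delta_0$.
\end{lemma}
\begin{proof}
Put $c_\Delta(v)=R^{-\operatorname{rank}\Delta}\operatorname{covol}h(v)\Delta$, with $c_{\{0\}}=1$. Choose a primitive $\Delta_0$ minimizing $\sup_Ic_\Delta$. Apply the quoted result to the primitive $\Delta\supsetneq\Delta_0$, with $\psi_\Delta=c_\Delta/\sup_Ic_{\Delta_0}$.

Let $v$ have a chain $\mathcal C$ and let $\mu\notin\Delta_0$. Take the largest $\Delta\in\mathcal C\cup\{\Delta_0\}$ that omits $\mu$. The primitive hull $\Delta'$ of $\Delta+\Z\mu$ is comparable with all of $\mathcal C$. Hence $|h(v)\mu|\ge R\psi_{\Delta'}(v)/\psi_\Delta(v)\ge\epsilon R$.
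\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If $N\le\delta^{-\poly}$, any fixed nonzero horizontal character will do. We therefore assume that $N$ is larger.

Average $F$ over the successive terms of the lower central series, and write $F-\int F$ as the sum of consecutive differences. One difference has average $\gtrsim\delta$ along $g$. It is defined on one of at most $m$ quotients of $G/\Gamma$, and has mean zero along the last central torus of that quotient. Approximate it by a Fej\'er sum of degree $O(\delta^{-2})$ along this torus, and select one term. After passing to the quotient and replacing $\delta$ by $\delta^{\poly}$, we have the hypotheses of Lemma \ref{lem:main}. This reduction is made only once.

Let $\Pi^+=\Pi_2\rtimes\R$, where $\exp(v\partial)$ acts by the shift $t\mapsto t+v$. Its Lie algebra $\mf p^+=\mf p_2\oplus\R\partial$ has dimension $d\le\poly$, and $\Gamma^+=\Pi_2^\Gamma\rtimes\Z$ is a lattice. By \eqref{eq:factor},
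\begin{equation}\label{eq:orbit}
\exp(n\partial)a_0\in a_n\Gamma^+,\qquad X_n:=\Ad_{a_n}^{-1}\partial=\partial+\omega_n.
\end{equation}
Fix a $\Gamma^+$-invariant rational lattice $\Lambda\subset(\mf p^+)^*$, and define
\[
h_n(v)\mu=\big(\mu\circ\Ad_{\exp(v\partial)a_n}^{-1},\ N\mu(X_n)\big).
\]
By \eqref{eq:orbit}, $h_n(v)$ and $h_0(n+v)$ differ by an automorphism of $\Lambda$ that does not depend on $v$.

Extend each $\lambda_n$ from Lemma \ref{lem:main} to $\mf p^+$ by letting $-\lambda_n(\partial)$ be the integer nearest to $\lambda_n(\omega_n)$. After multiplication by a bounded integer, $\lambda_n\in\Lambda$ and $|h_n(v)\lambda_n|\lesssim Q$ for $|v|\le1$.

Apply Lemma \ref{lem:km} to $h_0$ on $[-2N,2N]$, with $\epsilon=\delta^{2d^2}$ and $R=Q/(\delta\epsilon)$. The exceptional set has measure $O(\delta^2N)$. So for $\gtrsim\delta N$ values of $n$ there is a primitive sublattice $\Delta_n\ni\lambda_n$ with
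\[
\operatorname{covol}h_n(v)\Delta_n\le Q_1=\delta^{-\poly}\qquad(|v|\le N).
\]

Fix such an $n$. Let $W$ be the wedge product of a basis of $\Delta_n$, and define
\[
\Phi(X)=(\iota_XW,\ \ad_X^*W)\qquad(X\in\mf p^+),
\]
where $\iota$ denotes contraction. The bound at $v=0$ gives $|W|\lesssim Q_1$ and $|\iota_{X_n}W|\lesssim Q_1/N$. The polynomial $\exp(v\,\ad^*_{X_n})W$ is $O(Q_1)$ for $|v|\le N$, so its linear coefficient is $O(Q_1/N)$. Thus
\begin{equation}\label{eq:Phi}
|\Phi(\partial)+\Phi(\omega_n)|\lesssim Q_1/N.
\end{equation}
The matrix of $\Phi$ has rational entries of size $O(Q_1)$ with bounded denominators.

The space $\mf l=\mf p_2\cap\ker\Phi$ is a subalgebra, because $\iota_{[X,X']}=[\ad_X^*,\iota_{X'}]$. It is annihilated by $\Delta_n$, and in particular by $\lambda_n$. Suppose that evaluation at $(0,0)$ mapped $\mf l$ onto $\mf g/[\mf g,\mf g]$, and let $s$ be the step of $G$. The $s$-fold brackets of elements of $\mf l$ are $\mf z$-valued, and their values at $(0,0)$ would span $\mf z$. This contradicts the description of $\lambda_n$ in Lemma \ref{lem:main}.

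Hence some horizontal character $\eta\ne0$ satisfies
\[
\eta(X(0,0))=\sum_i\beta_i\Phi_i(X)\qquad(X\in\mf p_2),
\]
where the $\Phi_i$ are at most $d$ of the coordinates of $\Phi$. By Cramer's rule we may take $\eta$ and the $\beta_i$ of size at most $\delta^{-\poly}$, with $\sum_i\beta_i\Phi_i(\partial)\in\Z$. Then \eqref{eq:Phi} gives $\|\eta(\omega_n(0,0))\|\le\delta^{-\poly}/N$.

By \eqref{eq:factor}, $\eta(\omega_n(0,0))\equiv(\eta\circ g)'(n)$ modulo $\frac1{k!}\Z$. Multiply $\eta$ by $k!$ and pigeonhole over its possible values. We obtain $Q_2=\delta^{-\poly}$ and one character with $0<|\eta|\le Q_2$ such that
\[
\|(\eta\circ g)'(n)\|\le Q_2/N\quad\text{for at least $N/Q_2$ values of }n\in[N].
\]
By Lemma \ref{lem:rec} there is $0<q\le\delta^{-\poly}$ such that $q(\eta\circ g)'$ is within $\delta^{-\poly}/N$ of an integer polynomial on $[0,N]$. Comparing coefficients shows that $k!\,q\eta$ has the required properties.\qed

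\subsection{Proof of Corollary \ref{cor:flow}}
Normalize $\|F\|_{\rm Lip}=1$ and suppose that the error is at least $2\delta$, with $\delta$ small. For a translation, Theorem \ref{thm:main} gives $\eta\ne0$ with $|\eta|\lesssim\delta^{-A}$ and $T\|\eta(a)\|\lesssim\delta^{-A}$. The Diophantine condition then forces $T\lesssim\delta^{-(1+\nu)A}$.

For a flow, pass to a Riemann sum with $N=\lceil T\delta^{-A-2}\rceil$ terms and put $a=\exp(TX/N)$. The resulting character has $|\eta(a)|<1/2$. So $T|\eta(X)|=N\|\eta(a)\|\lesssim\delta^{-A}$, and we conclude as before.\qed

\appendix
\section{Polynomials that are often close to integers}
This is a form of \cite[Lemma 4.5]{GT} with polynomial exponents.

\begin{lemma}\label{lem:rec}
Let $Q\ge100k$ and $N\ge Q^{10k^2}$. Let $\varphi$ be a real polynomial of degree at most $k$ with $\|\varphi(n)\|\le Q/N$ for at least $N/Q$ integers $n\in[N]$. Then there are an integer $1\le q\le Q^{2k^2}$ and $\Psi\in\Z[n]$ with $|q\varphi-\Psi|\le Q^{4k^2}/N$ on $[0,N]$.
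\end{lemma}
\begin{proof}
Call these integers good. By repeated halving, find integer intervals $I_0\subset I_1\subset\dots\subset I_l=[N]$ in which good integers have density at least $1/Q$, with $|I_{i+1}|\le3|I_i|$ and $(k+1)Q\le|I_0|\le3(k+1)Q$. Each $I_i$ contains $k+1$ good nodes separated by at least $|I_i|/(2(k+1)Q)$.

Let $\Psi/q$ interpolate the integers nearest to $\varphi$ at the nodes of $I_0$, where $q\le Q^{2k^2}$ is their Vandermonde determinant. Suppose that $|\varphi-\Psi/q|\le Q/N$ at the nodes of $I_i$, as is true for $i=0$. By Lagrange's formula, $|\varphi-\Psi/q|\le Q^{2k+2}/N<1/(2q)$ on $I_{i+1}$. At each good point of $I_{i+1}$, the number $\Psi/q$ must therefore be the integer nearest to $\varphi$, and the induction continues. A last use of Lagrange's formula, with the nodes of $I_l$, gives the bound on $[0,N]$.
\end{proof}

\end{document}
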